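\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}

\newcommand{\qed}{\hfill$\Box$\bigskip}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Gm}{\Gamma_{\mathrm{m}}}
\newcommand{\Xs}{\mathcal{X}_{\mathrm{s}}}
\newcommand{\Trel}{T_{\mathrm{rel}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}

\begin{document}

\title{Relaxation Height in Planar Energy Landscapes:\\
the Barrier Exponent of the Two--Dimensional\\ Spin Glass is Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The energy barriers of the two--dimensional Edwards--Anderson spin glass are
commonly believed to grow as a positive power $L^\psi$ of the size of the system.
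We prove that, for every planar Ising model of bounded degree with $n$ spins and
arbitrary couplings, the relaxation height is at most of order $(\log n)^2$ times
the largest energy of a bond or of a pair of defects. We prove a similar bound on the
relaxation time at fixed temperature.
We then apply these results to the Gaussian spin glass in a square of side $L$.
With high probability its relaxation height lies between $c(\log L)^{1/2}$ and
$C(\log L)^{7/2}$, so that $\psi=0$. At every fixed temperature its relaxation
time is at most $\exp(L^{1/2+o(1)})$.
\end{abstract}

\section{Introduction}
\label{s:int}

At low temperature a spin system evolving by single flips moves downhill most of
the time, and leaves a local minimum of the energy only through a rare
fluctuation. Its slowest time scale is therefore set by the highest barrier
separating some configuration from the ground states. Cirillo and Nardi \cite{CN}
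call this number the \emph{relaxation height}. They showed that it coincides with
the maximal stability level of \cite{MNOS}, gave criteria to compute it when
there are several metastable states, and applied them to the Blume--Capel model.
The same number is the critical constant in Hajek's theorem on simulated
annealing \cite{H}.

These criteria start from a guess of the metastable states and of the critical
droplets. No such guess is available for the standard example of a landscape
with many metastable states, the Edwards--Anderson spin glass \cite{EA}. There
the number of local minima is exponential in the volume, their shape depends on the
disorder, and the computation of barriers is a hard algorithmic problem
\cite{M}.

The droplet theory of Fisher and Huse \cite{FH} postulates that barriers at scale
$L$ grow as $L^\psi$, with $\theta\le\psi\le d-1$, where $\theta$ is the stiffness
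exponent. In dimension two $\theta$ is numerically negative, but $\psi$ is
generally taken to be positive. Experiments gave $\psi\approx0.9$ \cite{Dek}, and
so did computations on very small samples \cite{GCB}. Drossel and Moore \cite{DM}
found $\psi=d-1$ on hierarchical lattices. Amoruso, Hartmann, and Moore \cite{AHM}
studied the barrier between the two ground states for $L\le40$ and obtained
$0.25<\psi<0.54$. Monthus and Garel \cite{MG} conjectured
$\psi=d_s/2\approx0.64$, where $d_s$ is the dimension of the domain walls. The
only rigorous upper bound we know is $O(L)$, obtained by flipping the spins row
by row.

We prove that $\psi=0$. With high probability, any two configurations of the
Gaussian model in a square of side $L$ can be joined by single spin flips without
exceeding the larger of their two energies by more than
$C(\log L)^{7/2}$ (Theorem~\ref{t:main}). In particular this bounds the stability
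level of every metastable state, and the barrier between the two ground states.

The proof replaces the guess of a critical droplet by a general principle. In a
planar Ising model, \emph{all barriers are controlled, up to a factor
$(\log n)^2$, by the energy needed to change the frustration of two faces}
(Theorem~\ref{t:height}). This holds for arbitrary couplings, and reduces the
minimax problem to a question about ground states. The idea is to build a spanning
tree of the dual graph whose branches consist of few pieces of optimal domain
walls. The complementary tree then prescribes the order in which the spins are
flipped.

The principle has a version at fixed temperature (Theorem~\ref{t:time}). For the
spin glass it lowers the general bound $e^{O(L)}$ on the relaxation time
\cite{BKMP} to $\exp(L^{1/2+o(1)})$ at every temperature
(Theorem~\ref{t:EAtime}). We do not expect the exponent $1/2$ to be sharp.

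We use several known ideas. The description of planar ground states by matchings
goes back to \cite{BMRU}. Complementary spanning trees are used as in the planar
separator theorem \cite{LT}, and a recursive bisection of domain walls is the
basis of the numerical method of \cite{AHM}. At fixed temperature we extend the
exchange argument of Jerrum and Sinclair \cite{JS} to many replicas. Our estimate of
the defect energies uses a finite--dimensional form of the isometry for the
divergence operator \cite[Section~1.3]{N}. Its combinatorial part was suggested by
the structure theory of optimal $T$--joins \cite{Se}.

Section~\ref{s:gen} states the results for general planar models, and
Section~\ref{s:EA} those for the spin glass. They are proved in
Sections~\ref{s:pgen} and \ref{s:pEA}, respectively.

\section{Barriers in planar Ising models}
\label{s:gen}

Throughout this section the couplings are arbitrary real numbers.

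\subsection{Energy landscape}

Let $G=(\Lambda,E)$ be a connected simple graph drawn in the plane, with $n\ge2$
vertices and maximal degree $\kappa$. Given $J\in\mathbb{R}^E$, the energy of
$\sigma\in\mathcal{X}:=\{-1,+1\}^\Lambda$ is
\begin{equation}
\label{ham}
H(\sigma):=-\sum_{e=\{x,y\}\in E}J_e\,\sigma(x)\sigma(y).
\end{equation}
We write $\|J\|:=\max_e|J_e|$ and denote by $\Xs$ the set of ground states.

A \emph{trajectory} is a sequence of configurations in which consecutive terms
differ at one site. Its \emph{height} is the largest energy along it. The
\emph{communication height} $\Phi(\sigma,\eta)$ is the least height of a
trajectory from $\sigma$ to $\eta$. For a set of targets we take the minimum over
the set. The \emph{stability level} of $\sigma\notin\Xs$ is
$\Phi(\sigma,\{H<H(\sigma)\})-H(\sigma)$, and the \emph{relaxation height} $\Gm$
is the largest stability level. By \cite[Section~2.3]{CN},
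\begin{equation}
\label{CN}
\Gm=\max_{\sigma\notin\Xs}\,[\Phi(\sigma,\Xs)-H(\sigma)].
\end{equation}
We shall bound the \emph{maximal barrier}
\[
\Gamma:=\max_{\sigma,\eta\in\mathcal{X}}
\big[\Phi(\sigma,\eta)-\max\{H(\sigma),H(\eta)\}\big].
\]
It dominates both $\Gm$ and the barrier $\Phi(\sigma_*,-\sigma_*)-H(\sigma_*)$
for reversing a ground state $\sigma_*$.

Let $\mu$ be the Gibbs measure at inverse temperature $\beta$, and let $\sigma^x$
be $\sigma$ flipped at $x$. In the Metropolis dynamics $\sigma$ jumps to
$\sigma^x$ at rate $\min\{1,\mu(\sigma^x)/\mu(\sigma)\}$. The \emph{relaxation
time} $\Trel$ is the inverse spectral gap, that is, the best constant in
\begin{equation}
\label{poincare}
\mathrm{Var}_\mu f\le\Trel\cdot\frac12\sum_{\sigma,x}
\min\{\mu(\sigma),\mu(\sigma^x)\}\,[f(\sigma^x)-f(\sigma)]^2 .
\end{equation}

\subsection{Definitions}

Let $F$ be the set of faces of $G$, the outer one included. Euler's formula gives
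$|F|\le2n$. We identify each edge with its dual, so that the dual graph is
$G^*=(F,E)$. From now on \emph{paths} and \emph{cycles} are self--avoiding, lie in
$G^*$, and are identified with their edge sets.

For $X\subset E$ let $\odd(X)$ be the set of faces with odd degree in $X$. We call
$X$ \emph{even} if $\odd(X)=\emptyset$. Set
\[
h(X):=\sum_{e\in X}J_e-\sum_{e\notin X}J_e,
\qquad
X(\sigma):=\{\{x,y\}\in E:\sigma(x)\neq\sigma(y)\}.
\]
The map $\sigma\mapsto X(\sigma)$ is two--to--one onto the even sets, and
$H(\sigma)=h(X(\sigma))$. For $S\subset F$ of even cardinality we let
\[
\cE(S):=\min_{\odd(X)=S}h(X),
\qquad
Z(S):=\sum_{\odd(X)=S}e^{-\beta h(X)}.
\]

\begin{definition}
\label{d:defect}
The \emph{defect energy} of two distinct faces $u,v$ is
\[
d(u,v):=\cE(\{u,v\})-\cE(\emptyset).
\]
We also set
\[
M:=\max\Big\{2\|J\|,\,\max_{u\neq v}|d(u,v)|\Big\},
\qquad
K:=\max\Big\{\beta\|J\|,\,
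\max_{u\neq v}\Big|\log\frac{Z(\{u,v\})}{Z(\emptyset)}\Big|\Big\}.
\]
\end{definition}

Let $\gamma$ be a path from $u$ to $v$, and let $J^\gamma$ be obtained from $J$ by
changing the signs on $\gamma$. Then $h_{J^\gamma}(X)=h_J(X\sd\gamma)$, whence
\begin{equation}
\label{gauge}
\cE_{J^\gamma}(S)=\cE_J(S\sd\{u,v\}),
\qquad
Z_{J^\gamma}(S)=Z_J(S\sd\{u,v\}).
\end{equation}
Thus $d(u,v)$ is the change in the ground state energy when the frustration of $u$
and $v$ is reversed. It can have either sign.

\subsection{Results}

\begin{theorem}
\label{t:height}
For every $G$ and $J$ as above,
\[
\Gm\le\Gamma\le50\,\kappa\,M\,(1+\log_2n)^2 .
\]
\end{theorem}

No information on the metastable states is required. For the ferromagnet in a
square of side $L$ both $M$ and $\Gamma$ are of order $L$, so in that case only
the logarithms are lost.

\begin{theorem}
\label{t:time}
Assume that $G$ is $2$--connected and that all its faces, with at most one
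exception, are triangles. Then, for every $J$ and $\beta$,
\[
\log\Trel\le C\,\kappa\,(K+\log n)(\log n)^2,
\]
where $C$ is a universal constant.
\end{theorem}

The theorem applies to a square box, after adding to each plaquette a diagonal with zero
coupling. Some dependence on the defects is needed, since there are frustrated
models on the square lattice with $|J_e|=1$ that mix in exponential time \cite{GR}.

\section{Metastable behavior of the Edwards--Anderson model}
\label{s:EA}

We now take random couplings. By the above theorems, the only model dependent
input we need is an estimate of $M$ or of $K$.

\subsection{The Edwards--Anderson model}

The Edwards--Anderson model of side $L$ is given by (\ref{ham}) on the nearest
neighbor graph of $\{1,\dots,L\}^2$, with free boundary conditions and independent
identically distributed couplings. We denote by $\bP$ and $\bE$ the probability
and the expectation over the couplings.

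\begin{condition}
\label{c:law}
The couplings are independent, with a common even log--concave density $\rho$ of
variance one.
\end{condition}

The main example is the standard Gaussian law. The uniform and two--sided
exponential laws are also allowed.

\subsection{Relaxation height of the Edwards--Anderson model}

The next two lemmas hold on every graph $G$ as in Section~\ref{s:gen}. Let
$\mathcal{R}(u,v)$ be the effective resistance between $u$ and $v$ in $G^*$, each
edge having unit resistance.

\begin{lemma}
\label{l:var}
Under Condition~\ref{c:law}, for all distinct faces $u,v$,
\[
\bE\,d(u,v)^2\le\big(4+\rho(0)^{-2}\big)\,\mathcal{R}(u,v).
\]
\end{lemma}

\begin{lemma}
\label{l:tail}
Under Condition~\ref{c:law}, if $s>0$ and $\bE\,d(u,v)^2\le s^2$, then
\[
\bP(|d(u,v)|\ge t)\le2\cdot2^{-t/s}\qquad\text{for all }t\ge2s.
\]
\end{lemma}

Resistances in the square lattice grow logarithmically. Together with
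Theorem~\ref{t:height}, this gives our main result.

\begin{theorem}
\label{t:main}
Consider the Edwards--Anderson model under Condition~\ref{c:law}, and let $a>0$.
There is $C=C(a,\rho)$ such that, for $L$ large, the following hold with
probability at least $1-L^{-a}$:
\begin{enumerate}
\item for all $\sigma,\eta\in\mathcal{X}$,
\[
\Phi(\sigma,\eta)\le\max\{H(\sigma),H(\eta)\}+C(\log L)^{7/2},
\]
and in particular $\Gm\le C(\log L)^{7/2}$;
\item if the couplings are Gaussian, then $\Gm$ and the barrier between the two
ground states are both at least $2(\log L)^{1/2}-18$.
\end{enumerate}
\end{theorem}

In the Gaussian case the barriers thus diverge, but $\log\Gm/\log L\to0$ in
probability. The same is true for the barrier between the ground states, which is
the quantity used to define $\psi$ in \cite{GCB,AHM}.

\subsection{Relaxation time at fixed temperature}

\begin{theorem}
\label{t:EAtime}
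Consider the Edwards--Anderson model with a symmetric coupling law having all
moments finite, for instance Gaussian or uniform on $\{-1,+1\}$. For every $a>0$
there is $C$, depending only on $a$ and on the law, such that for $L$ large and
every $\beta>0$
\[
\bP\Big(\log\Trel\le C(1+\beta)\,L^{1/2}(\log L)^{5/2}\Big)\ge1-L^{-a}.
\]
\end{theorem}

\subsection{Remarks on the results}

Theorem~\ref{t:main} has the usual dynamical consequences. At fixed $L$, the limit
of $\beta^{-1}\log\Trel$ as $\beta\to\infty$ equals
$\max_{\sigma,\eta}[\Phi(\sigma,\eta)-H(\sigma)-H(\eta)]+\min H$ by \cite{HS}, and
this is at most $\Gamma$. By \cite{H}, annealing with temperature $c/\log t$
converges to the ground states as soon as $c\ge\Gm$. Hence a constant $c$ of order
$(\log L)^{7/2}$ is enough, in place of one of order $L$. Both statements are
asymptotic at fixed $L$.

Some questions are left open. We do not know the exact power of the logarithm in
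Theorem~\ref{t:main}, and we have not treated periodic boundary conditions. More
importantly, we prove Lemma~\ref{l:var} only at zero temperature. At fixed
temperature we estimate $K$ by the classical argument of Aizenman and Fisher and of
Newman and Stein (see \cite{St}), which is the source of the factor $L^{1/2}$. By
Theorem~\ref{t:time}, a polylogarithmic bound on $K$ would give a quasi--polynomial
relaxation time.

\section{Proof of the general results}
\label{s:pgen}

We write
\[
\lambda:=1+\log_2n,\qquad k:=\kappa\lambda.
\]
For $A\subset\Lambda$, let $G[A]$ be the induced subgraph and $\partial A$ the set
of edges with exactly one endpoint in $A$. The set $\partial A$ is even, and
flipping the spins in $A$ changes $X(\sigma)$ into $X(\sigma)\sd\partial A$. We
often use that a set $X\subset E$ is an edge--disjoint union of an even set and of
$|\odd(X)|/2$ paths, which pair up the faces of $\odd(X)$.

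\subsection{Some results on planar graphs}

A nonempty set $B\subset\Lambda$ is \emph{admissible} if $G[B]$ is connected and
$G[\Lambda\setminus B]$ is connected or empty.

\begin{lemma}
\label{l:dec}
Every $A\subset\Lambda$ can be written as $B_1\sd\cdots\sd B_q$, with $q\le n$ and
each $B_j$ admissible, in such a way that
\begin{enumerate}
\item $\partial A$ is the disjoint union of the sets $\partial B_j$;
\item no edge of $G[B_j]$ belongs to $\partial B_j\cup\cdots\cup\partial B_q$.
\end{enumerate}
\end{lemma}

\noindent Proof of Lemma~\ref{l:dec}.
The cases $A=\emptyset$ and $A=\Lambda$ are trivial. Otherwise contract each
connected component of $G[A]$ and of $G[\Lambda\setminus A]$ to a point. Let $B_1$
be the component corresponding to a leaf of a spanning tree of the resulting
graph. Then $B_1$ is admissible, $\partial B_1\subset\partial A$, and no edge of
$G[B_1]$ is in $\partial A$. The set $A\sd B_1$ has boundary
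$\partial A\setminus\partial B_1$ and gives rise to fewer components. We conclude by
induction on the number of components.
\qed

Let $B$ be admissible. If $B\neq\Lambda$, the connected graph
$G[\Lambda\setminus B]$ lies in a single face of $G[B]$. We let $R_B$ be the set
of faces of $G$ contained in that face. If $B=\Lambda$, we let $R_B$ consist of
one fixed face. In both cases set $U_B:=F\setminus R_B$.

The elements of $U_B$ are faces of $G[B]$, so every dual edge incident to $U_B$ is
an edge of $G[B]$. The dual of $G[B]$ is obtained from $G^*$ by keeping the edges
of $G[B]$ and identifying $R_B$ to one point.

Suppose that for each $z\in U_B$ we are given a path $P_z$ from $z$ to $R_B$, which
meets $R_B$ only at its end. These paths may cross and overlap in any way. A
\emph{segment} is a subpath of some $P_z$, run in either direction.

\begin{lemma}
\label{l:forest}
There is a spanning forest of $G^*$, with exactly one face of $R_B$ in each tree,
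such that the path in the forest from any face to $R_B$ is a concatenation of at
most $4\lambda$ segments.
\end{lemma}

\noindent Proof of Lemma~\ref{l:forest}.
Step 1: halving.
Let $S=\{z_1,\dots,z_p\}\subset U_B$ be nonempty. For $j=1,\dots,p$, let $a_j$ be
the first face of $P_{z_j}$ lying in $R_B\cup Q_1\cup\cdots\cup Q_{j-1}$, and let
$Q_j$ be the set of faces of $P_{z_j}$ strictly before $a_j$. The sets $Q_j$ are
disjoint, and their union $W$ contains $S$. Some of them may be empty, but a
nonempty $Q_j$ starts at $z_j$.

Give $z_j$ depth one if $a_j\in R_B$. If $a_j\in Q_i$, give it the depth of $z_i$
plus one. Split $S$ according to the parity of the depth, and let $S'$ be the
smaller class, so that $|S'|\le|S|/2$. We now draw arrows.
\begin{itemize}
\item[--] If $z_j\in S'$, each face of $Q_j\setminus\{z_j\}$ points backward along
$P_{z_j}$.
\item[--] If $z_j\notin S'$, each face of $Q_j$ points forward along $P_{z_j}$.
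\end{itemize}
If $z_j\notin S'$ and $a_j\in Q_i$, then $z_i\in S'$ by parity. Therefore the arrows
lead from any face of $W$ to $S'\cup R_B$ along a path made of at most two
segments. This path stays in $W\cup R_B$.

Step 2: iteration.
Set $S_0:=U_B$ and $S_{i+1}:=S_i'$, as long as $S_i$ is nonempty. There are at most
$1+\log_2(2n)\le2\lambda$ stages. Let $W_i\supset S_i$ be the set $W$ of stage $i$.
The \emph{level} of $z\in U_B$ is the largest $i$ with $z\in W_i$. A face of level
$i$ is not in $S_{i+1}$, so it has an arrow at stage $i$. We keep this arrow and
discard all its other ones.

Start from a face of level $i$ and follow the arrows that were kept. They agree with
those of stage $i$ until we meet $R_B$ or a face of higher level. This happens at
the latest on reaching $S_{i+1}\cup R_B$, hence within two segments. So we reach $R_B$
without repetitions, after at most $4\lambda$ segments. The arrows that were kept
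form the required forest.
\qed

The next lemma is the core of the construction. It flips $B$ in such a way that
the moving interface always has few pieces, however long they may be.

\begin{lemma}
\label{l:sweep}
There is an enumeration $b_1,b_2,\dots$ of $B$ with the following property. For
every initial set $B'=\{b_1,\dots,b_i\}$, the boundary $\partial B'$ is a disjoint
union $Y_0\cup Y_1\cup Y_2$, where
\begin{enumerate}
\item $Y_0$ consists of at most $k$ edges of $G[B]$;
\item $Y_1$ consists of edges of $G[B]$ and is an edge--disjoint union of at most
$16k\lambda$ segments;
\item $Y_2\subset\partial B$ and $|\odd(Y_2)|\le2k$.
\end{enumerate}
\end{lemma}

\noindent Proof of Lemma~\ref{l:sweep}.
Let $\mathcal{F}$ be the forest of Lemma~\ref{l:forest}. It is a spanning tree of
the dual of $G[B]$. By planar duality, the remaining edges of $G[B]$ form a
spanning tree $\mathcal{T}$ of $G[B]$. Root $\mathcal{T}$ anywhere and enumerate $B$
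by depth--first search, visiting the children of each vertex in increasing order of
the size of their subtrees.

Let $Y_0:=\partial B'\cap\mathcal{T}$, $Y_1:=\partial B'\cap\mathcal{F}$, and
$Y_2:=\partial B'\cap\partial B$. These sets partition $\partial B'$.

An edge of $Y_0$ joins $b_i$, or one of its ancestors, to a child not yet visited.
If a proper ancestor of $b_i$ has such a child, the subtree of its child leading to
$b_i$ has at most half the size of its own subtree. There are thus at most $\log_2n$
such ancestors, and $|Y_0|\le\kappa\lambda=k$.

For $e\in Y_0$, let $Z_e$ be the symmetric difference of $\{e\}$ and of the two paths
in $\mathcal{F}$ from the dual endpoints of $e$ to $R_B$. The set $\odd(Z_e)$ is
contained in $R_B$ and has at most two elements. The set $Y_0\cup Y_1$ has even degree
at each face of $U_B$, since $\partial B'$ is even and $Y_2$ has no edge incident to
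$U_B$. Hence the symmetric difference of $Y_0\cup Y_1$ and of all the $Z_e$ is a
subset of $\mathcal{F}$ with no odd face in $U_B$. Such a subset is empty, because
each tree of $\mathcal{F}$ has only one face in $R_B$. Therefore
\[
Y_0\cup Y_1=\mathop{\triangle}_{e\in Y_0}Z_e .
\]
It follows that $\odd(Y_2)=\odd(Y_0\cup Y_1)$ has at most $2k$ elements.

It also follows that $Y_1$ is a symmetric difference of at most $2k$ paths, so that
$|\odd(Y_1)|\le4k$. Being acyclic, $Y_1$ is an edge--disjoint union of at most $2k$
paths of $\mathcal{F}$. Each of them is made of at most two subpaths of paths to
$R_B$, hence of at most $8\lambda$ segments.
\qed

\subsection{Relaxation height}

\noindent Proof of Theorem~\ref{t:height}.
Fix a ground state $\sigma_*$. For $e=\{x,y\}$ and $X\subset E$ set
\begin{equation}
\label{w}
w_e:=2J_e\,\sigma_*(x)\sigma_*(y),
\qquad
w(X):=\sum_{e\in X}w_e .
\end{equation}
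Then $h(X(\sigma_*)\sd X)=H(\sigma_*)+w(X)$. Consequently $w(X)\ge0$ for even $X$, and
\begin{equation}
\label{dmin}
d(u,v)=\min_{\odd(X)=\{u,v\}}w(X).
\end{equation}
Splitting a set into paths and an even part, we obtain two facts. First, the minimum
in (\ref{dmin}) is attained by a path, which we call a \emph{geodesic}. Second,
\begin{equation}
\label{lower}
w(X)\ge-\tfrac12M\,|\odd(X)|\qquad\text{for all }X\subset E.
\end{equation}
A geodesic has weight at most $M$, and removing a subpath from it leaves at most two
paths. By (\ref{lower}), \emph{every subpath of a geodesic has weight at most
$3M$}.

Let $\sigma\in\mathcal{X}$, and let $A$ be the set of sites where it differs from
$\sigma_*$. Take $B_1,\dots,B_q$ from Lemma~\ref{l:dec} and flip these sets one
after the other. Just before $B_j$ is flipped the energy is $H(\sigma_*)+w(X)$,
where $X=\partial B_j\cup\cdots\cup\partial B_q$. This is at most $H(\sigma)$,
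because each $w(\partial B_i)$ is nonnegative.

For $z\in U_{B_j}$, let $P_z$ be a geodesic from $z$ to a face of $R_{B_j}$, stopped
when it first meets $R_{B_j}$. Flip the spins of $B_j$ in the order given by
Lemma~\ref{l:sweep}. At any intermediate step $Y_2\subset X$, while $Y_0$ and $Y_1$
are disjoint from $X$ by Lemma~\ref{l:dec}. Hence, using (\ref{lower}) for $Y_2$,
\begin{align*}
w(X\sd\partial B')-w(X)&=w(Y_0)+w(Y_1)-w(Y_2)\\
&\le kM+16k\lambda\cdot3M+kM\le50\,\kappa M\lambda^2 .
\end{align*}
We have shown that $\Phi(\sigma,\sigma_*)\le H(\sigma)+50\kappa M\lambda^2$ for every
$\sigma$. Joining $\sigma$ to $\eta$ through $\sigma_*$ gives the bound on $\Gamma$,
and $\Gm\le\Gamma$ by (\ref{CN}).
\qed

\subsection{Relaxation time}

\noindent Proof of Theorem~\ref{t:time}.
We use the same sweep, with the geodesics replaced by paths found in independent
replicas. All arbitrary choices are made by fixed deterministic rules.

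Step 1: several defects.
Let $u\in S\subset F$, with $|S|$ even. If $\odd(X)=S$ and $X'$ is even, then
$X\sd X'$ contains a path $P$ from $u$ to another face $v\in S$. Choose $P$ as a
function of $X\sd X'$. The map $(X,X')\mapsto(X\sd P,X'\sd P)$ preserves $X\sd X'$,
so it is injective. It also preserves $h(X)+h(X')$. Thus
\[
Z(S)Z(\emptyset)\le\sum_{v\in S\setminus\{u\}}Z(S\setminus\{u,v\})\,Z(\{u,v\}),
\]
and by induction
\begin{equation}
\label{many}
Z(S)\le(2ne^K)^{|S|/2}Z(\emptyset).
\end{equation}

Step 2: a random trajectory.
Let $\sigma$ and $\eta$ have law $\mu$. For each pair $\{u,v\}$ of distinct faces,
let $\zeta_{uv}$ have law $e^{-\beta h}/Z(\{u,v\})$ on the edge sets whose odd faces
are $u$ and $v$. All these variables are independent.

Decompose $A:=\{x:\sigma(x)\ne\eta(x)\}$ by Lemma~\ref{l:dec}. For $j\le q$, let
$\sigma_j$ and $\eta_j$ be obtained by flipping $B_1\sd\cdots\sd B_{j-1}$ in both
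$\sigma$ and $\eta$. This operation preserves $A$. It also preserves
$H(\sigma)+H(\eta)$, since it only changes edges of
$\partial A=X(\sigma)\sd X(\eta)$. For fixed $j$ it is therefore a measure
preserving involution of the event $\{q\ge j\}$.

For $z\in U_{B_j}$ choose $z'\in R_{B_j}$. The set $X(\sigma_j)\sd\zeta_{zz'}$
contains a path from $z$ to $z'$. Let $P_z$ be this path, stopped when it first meets
$R_{B_j}$. Starting from $\sigma_j$, flip $B_j$ in the order given by
Lemma~\ref{l:sweep}. Let $\tau_{j,i}$ be the configuration after $i$ of these flips,
for $0\le i<|B_j|$. Altogether we get a trajectory from $\sigma$ to $\eta$ with at
most $n^2$ steps.

We claim that, for all $j$, $i$, and $\tau\in\mathcal{X}$,
\begin{equation}
\label{density}
\mathrm{Prob}(\tau_{j,i}\text{ is defined and equals }\tau)\le N\mu(\tau),
\qquad N:=e^{Ck\lambda(K+\log n)} .
\end{equation}

Step 3: exchange with the replicas.
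Fix $j$ and $i$, and let $B'$ be the set of the first $i$ sites of $B_j$. Call
\emph{replicas} the sets $X(\eta_j)$ and $\zeta_{uv}$. Decompose $\partial B'$ as in
Lemma~\ref{l:sweep}.

Label each segment of $Y_1$ with the replica $\zeta_{zz'}$ it comes from. Since $B_j$
is admissible, $\partial B_j$ is empty or is a minimal cut, that is, a cycle of
$G^*$. Hence $Y_2$ is an edge--disjoint union of at most $k$ paths, and we label them with
$X(\eta_j)$. Cut all these paths at the exceptional face, if they pass through it.

We obtain $m\le34k\lambda$ edge--disjoint \emph{pieces}, whose union is
$Y_1\cup Y_2$. A piece with label $\xi$ is contained in $X(\sigma_j)\sd\xi$. Each of
its interior faces is a triangle, and has even degree in $X(\sigma_j)\sd\xi$.

Replace $X(\sigma_j)$ by $X':=X(\sigma_j)\sd\partial B'=X(\tau_{j,i})$. Replace each
replica $\xi$ by its symmetric difference $\xi'$ with the pieces labelled $\xi$. On
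each piece two opposite values are exchanged. So only $Y_0$ contributes to the change
in the total energy of these sets, which is at most $2k\|J\|$.

Step 4: decoding.
The \emph{code} of this operation consists of $Y_0$ and, for each piece, of its
label, its two ends, its first edge, and its length. There are at most
$n^{Ck\lambda}$ codes. We check that the code and the new sets determine the old
ones.

Let $a$ be an interior face of a piece $Q$ with label $\xi$. It has three edges, two
of which are in $Q$. By parity the third one belongs neither to $\partial B'$ nor to
$X(\sigma_j)\sd\xi$. It is therefore changed in none of the sets, while the edges of
$Q$ are changed both in $X(\sigma_j)$ and in $\xi$. Hence $X'\sd\xi'$ contains at $a$
exactly the two edges of $Q$. We can thus trace $Q$ in $X'\sd\xi'$ from its first
edge. This recovers all the pieces, and the operation can be undone.

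The code also determines the sets $\odd(\xi')$. At most $m$ replicas are modified, and
for these the cardinalities of $\odd(\xi')$ sum to at most $4m$. By Step~2, the law of
$X(\sigma_j)$ and of the replicas on $\{q\ge j\}$ is bounded by the product of the
laws $e^{-\beta h}/Z(\cdot)$. Summing over the new replicas, the probability of a
given code together with $X'=X(\tau)$ is at most
\[
e^{2kK}\,\frac{e^{-\beta H(\tau)}}{Z(\emptyset)}
\prod_{\xi\text{ modified}}\frac{Z(\odd(\xi'))}{Z(\odd(\xi))}
\le
2\mu(\tau)\,e^{2kK}\,e^{mK}(2ne^K)^{2m}.
\]
Here we used (\ref{many}) and $Z(\odd(\xi))\ge e^{-K}Z(\emptyset)$. Summing over the
codes proves (\ref{density}).

Step 5: conclusion.
We have $\mathrm{Var}_\mu f=\frac12\mathrm{E}[(f(\sigma)-f(\eta))^2]$. The
Cauchy--Schwarz inequality along the trajectory and (\ref{density}) give
\[
\mathrm{Var}_\mu f\le\frac{n^4N}{2}\sum_{\tau,x}\mu(\tau)\,[f(\tau^x)-f(\tau)]^2 .
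\]
Since $\mu(\tau)\le e^{2\kappa K}\min\{\mu(\tau),\mu(\tau^x)\}$, comparison with
(\ref{poincare}) yields $\Trel\le n^4Ne^{2\kappa K}$.
\qed

\section{Proof of results concerning the Edwards--Anderson model}
\label{s:pEA}

\subsection{Defect energies}

\noindent Proof of Lemma~\ref{l:var}.
We write $d(u,v)$ as a sum of increments against a unit flow. We then show that the
correlations between the increments are given by a negative semidefinite form, up to
a bounded diagonal term.

Step 1: increments.
Orient each dual edge $e$ from $e^-$ to $e^+$. In this proof the letters $e$ and $f$
denote edges that are not loops of $G^*$. Set
\[
\varphi(z):=\cE(\{u\}\sd\{z\}),\qquad g_e:=\varphi(e^+)-\varphi(e^-).
\]
By Thomson's principle \cite[Chapter~2]{LP} there is a deterministic unit flow $\iota$
from $u$ to $v$ with $\sum_e\iota_e^2=\mathcal{R}(u,v)$. Summation by parts gives
\begin{equation}
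\label{flow}
d(u,v)=\varphi(v)-\varphi(u)=\sum_e\iota_e\,g_e .
\end{equation}

Let $h_e$ be $h$ with the term of the edge $e$ omitted, and set
\[
A_e^\pm:=\min\big\{h_e(X):\ e\notin X,\ \odd(X)=\{u\}\sd\{e^\pm\}\big\},
\qquad
y_e:=\tfrac12(A_e^+-A_e^-).
\]
These minima exist because $G$ has no loops, so that $G^*$ has no bridges. They do
not depend on $J_e$, and almost surely they have unique minimizers $X_e^\pm$.
According to whether $e$ is used or not,
\[
\varphi(e^\pm)=\min\{A_e^\pm-J_e,\;A_e^\mp+J_e\}
=\tfrac12(A_e^++A_e^-)-|y_e\mp J_e| .
\]
Therefore
\begin{equation}
\label{g}
g_e=g(J_e,y_e),\qquad g(t,y):=|y+t|-|y-t| .
\end{equation}
The function $y_e$ is Lipschitz and piecewise linear in $J$. For $f\neq e$, almost
surely,
\[
r_{ef}:=\frac{\partial y_e}{\partial J_f}
=\mathbf{1}\{f\in X_e^+\}-\mathbf{1}\{f\in X_e^-\}.
\]

Step 2: the cycles $C_e$.
The set $X_e^+\sd X_e^-$ contains no cycle. Otherwise, exchanging that cycle between
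the two minimizers would preserve the sum of their energies and contradict
uniqueness. So this set is a path from $e^-$ to $e^+$, and together with $e$ it forms
a cycle $C_e$.

Fix a direction of travel on every cycle of $G^*$. Let $o(e)=\pm1$ according to
whether the orientation of $e$ agrees with that of $C_e$ or not. We claim that, for
$e\ne f$,
\begin{equation}
\label{skew}
r_{ef}\,r_{fe}=-o(e)\,o(f)\,\mathbf{1}\{C_e=C_f\}.
\end{equation}

The left--hand side is nonzero exactly when $f\in C_e$ and $e\in C_f$. Suppose first
that $f\in C_e$. The path $C_e\setminus\{e\}$, run from $e^-$ to $e^+$, crosses $f$
from a face $p$ to a face $q$. Let $P^1$ and $P^2$ be its parts before and after $f$.
Define two sets $X_p$ and $X_q$ by requiring $X_p\sd X_q=C_e\setminus\{f\}$ and
\[
X_p:=X_e^-\sd P^1\ \text{ if }r_{ef}=1,
\qquad
X_q:=X_e^+\sd P^2\ \text{ if }r_{ef}=-1 .
\]
Neither set contains $f$. Moreover $\odd(X_p)=\{u\}\sd\{p\}$ and
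$\odd(X_q)=\{u\}\sd\{q\}$. Outside $C_e$ both sets agree with $X_e^\pm$. On $C_e$ the
contributions to the energy cancel within each of the two pairs. Hence
\[
A_f^++A_f^-\le h_f(X_p)+h_f(X_q)=A_e^++A_e^- .
\]

If also $e\in C_f$, the opposite inequality holds by symmetry. Then $X_p$ and $X_q$
are the minimizers associated with $f$, and $C_f=C_e$. By construction
$\mathbf{1}\{e\in X_q\}-\mathbf{1}\{e\in X_p\}=r_{ef}$. Thus $r_{fe}=r_{ef}$ if
$(f^-,f^+)=(p,q)$, and $r_{fe}=-r_{ef}$ otherwise. The first case is the one in which
$e$ and $f$ point in opposite directions around the cycle. This proves (\ref{skew}).

Grouping the edges according to their cycle, we get for all real numbers $\alpha_e$
\begin{equation}
\label{psd}
\sum_{e\ne f}\alpha_e\alpha_f\,r_{ef}r_{fe}
=\sum_e\alpha_e^2-\sum_{C}\Big(\sum_{e:\,C_e=C}o(e)\,\alpha_e\Big)^2
\le\sum_e\alpha_e^2 .
\end{equation}

Step 3: integration by parts.
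For $\rho(s)>0$ let
\[
b(s,y):=\frac1{\rho(s)}\int_s^\infty g(t,y)\,\rho(t)\,dt .
\]
Denote derivatives in $y$ by a prime. Both $g(t,y)$ and
$g'(t,y)=2\,\mathrm{sign}(t)\,\mathbf{1}\{|t|>|y|\}$ are odd in $t$, so their integrals
against $\rho$ vanish. Since $\rho$ has exponential tails, for every Lipschitz
function $\chi$ we have
\begin{equation}
\label{ibp}
\begin{split}
\int g(t,y)\,\chi(t)\,\rho(t)\,dt&=\int b(t,y)\,\frac{d\chi}{dt}\,\rho(t)\,dt,\\
\int g'(t,y)\,\chi(t)\,\rho(t)\,dt&=\int b'(t,y)\,\frac{d\chi}{dt}\,\rho(t)\,dt .
\end{split}
\end{equation}
Log--concavity gives $\rho(s+t)/\rho(s)\le\rho(t)/\rho(0)$ for $s,t\ge0$. Hence
\begin{equation}
\label{hazard}
0\le b'(s,y)=\frac{2}{\rho(s)}\int_{\max\{|s|,|y|\}}^\infty\rho(t)\,dt
\le\frac1{\rho(0)} .
\end{equation}

Let $e\ne f$. Apply the first identity in (\ref{ibp}) to the variable $J_e$, on which
$y_e$ does not depend. Then apply the second one to $J_f$, on which $y_f$ and $r_{fe}$
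do not depend. This gives
\begin{align*}
\bE[g_eg_f]&=\bE\big[b(J_e,y_e)\,g'(J_f,y_f)\,r_{fe}\big]\\
&=\bE\big[b'(J_e,y_e)\,b'(J_f,y_f)\,r_{ef}\,r_{fe}\big].
\end{align*}
The chain rule is legitimate: $b$ is continuously differentiable in $y$, and
$|J_f|\ne|y_f|$ almost surely.

Finally, square (\ref{flow}) and use (\ref{psd}) with $\alpha_e=\iota_e\,b'(J_e,y_e)$.
By (\ref{hazard}) and $|g_e|\le2|J_e|$,
\[
\bE\,d(u,v)^2\le\sum_e\iota_e^2\,\big(\bE g_e^2+\rho(0)^{-2}\big)
\le\big(4+\rho(0)^{-2}\big)\,\mathcal{R}(u,v).
\]
\qed

\noindent Proof of Lemma~\ref{l:tail}.
By (\ref{gauge}), the map $J\mapsto J^\gamma$ changes the sign of $d(u,v)$. It
preserves $\bP$, so $d(u,v)$ has a symmetric law. Set $S(t):=\bP(d(u,v)\ge t)$. Then
$S(0)\ge1/2$, and $S(2s)\le1/8$ by Chebyshev's inequality.

Almost surely the ground state is unique up to a global flip. A configuration
$\sigma_*$ is a ground state exactly when the vector $w$ in (\ref{w}) belongs to the
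convex cone
\[
\mathcal{K}:=\{w\in\mathbb{R}^E:\ w(X)\ge0\text{ for all even }X\}.
\]
Sum over the $2^{n-1}$ possible pairs $\pm\sigma_*$ and use that $\rho$ is even. We
find that $w/2$ has density $2^{n-1}\mathbf{1}_{\mathcal{K}}\prod_e\rho(\cdot)$, which
is log--concave.

By (\ref{dmin}), $d(u,v)$ is a concave function of $w$, so the set
$\{(w,t):w\in\mathcal{K},\ d(u,v)\ge t\}$ is convex. Pr\'ekopa's theorem \cite{P}
states that marginals of log--concave functions are log--concave. Hence $S$ is
log--concave, and for $t\ge2s$
\[
S(t)\le S(0)\Big(\frac{S(2s)}{S(0)}\Big)^{t/(2s)}\le2^{-t/s}.
\]
The lower tail follows by symmetry.
\qed

\subsection{Relaxation height of the Edwards--Anderson model}

\noindent Proof of Theorem~\ref{t:main}.
Item 1.
We first recall the standard bound on resistances. From a plaquette $z$, run the
random up--right path of P\'olya's urn, whose position after $j$ steps is uniform on
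$j+1$ points. Stop it when it enters the outer face, which takes at most $2L$ steps.

The probabilities of crossing the edges define a unit flow. Those of step $j+1$ sum to
at most one, and each of them is at most $1/(j+1)$. The energy of the flow is thus at most
$\sum_{j=1}^{2L}1/j$. Since the effective resistance is a metric,
\[
\mathcal{R}(u,v)\le2(1+\log2L)\qquad\text{for all faces }u,v.
\]

By Lemma~\ref{l:var}, we can use Lemma~\ref{l:tail} with $s$ of order $(\log L)^{1/2}$.
There are fewer than $L^4$ pairs of faces, and $\rho$ has exponential tails. A union
bound gives
\[
\bP\big(M\le C(\log L)^{3/2}\big)\ge1-\tfrac12L^{-a}.
\]
The item follows from Theorem~\ref{t:height} with $\kappa=4$ and $n=L^2$.

Item 2.
Let $t:=(\log L)^{1/2}$, with $L$ so large that $t>9$. Call an edge $e$ away from the
boundary \emph{stiff} if $|J_e|\ge t$ and the six edges adjacent to it have couplings
of modulus at most one. We can find $cL^2$ edges for which these groups of seven edges
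are disjoint. Each of them is stiff with probability at least $c\,t^{-1}L^{-1/2}$,
independently of the others. So, with probability at least $1-e^{-L}$ for $L$ large,
there are two stiff edges $e_1,e_2$ with no common endpoint.

Say that $\sigma$ violates $e=\{x,y\}$ if $J_e\sigma(x)\sigma(y)<0$. If $\sigma$
violates a stiff edge, flipping one of its endpoints lowers the energy by at least
$2t-6$. Hence $H(\sigma)\ge\min H+2t-6$. In particular the ground states $\pm\sigma_*$
violate neither $e_1$ nor $e_2$. A trajectory from $\sigma_*$ to $-\sigma_*$ must
violate $e_1$, so its height is at least $\min H+2t-6$.

Now let $\sigma$ be $\sigma_*$ with both endpoints of $e_1$ flipped, so that
$H(\sigma)\le\min H+12$. A trajectory from $\sigma$ to $\pm\sigma_*$ must flip an
endpoint of $e_1$ or of $e_2$. The first such flip violates that edge. Thus
$\Phi(\sigma,\Xs)-H(\sigma)\ge2t-18$, and (\ref{CN}) concludes the proof.
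\qed

\subsection{Relaxation time at fixed temperature}

\noindent Proof of Theorem~\ref{t:EAtime}.
Add to each plaquette a diagonal with zero coupling. This changes neither the energy
nor the dynamics, and Theorem~\ref{t:time} applies with $\kappa\le6$. It remains to
estimate $K$.

For each pair of faces $u,v$ fix a path $\gamma$ joining them, with at most $4L$ edges.
All moments of the couplings are finite. So, by Markov's inequality with a high enough
power, with probability at least $1-\frac12L^{-a}$ we have
\[
\|J\|\le L^{1/2}
\qquad\text{and}\qquad
\sum_{e\in\gamma}J_e^2\le CL\ \text{ for all these paths.}
\]

Condition on the moduli of all the couplings and on their signs outside $\gamma$. By
(\ref{gauge}),
\[
D:=\log\frac{Z(\{u,v\})}{Z(\emptyset)}
=\log Z_{J^\gamma}(\emptyset)-\log Z_J(\emptyset)
\]
is an odd function of the signs on $\gamma$, so it has conditional mean zero. Changing
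the sign of $J_e$ changes $D$ by at most $4\beta|J_e|$. By the bounded differences
inequality \cite{McD}, the conditional probability that $|D|\ge t$ is at most
\[
2\exp\Big(-\frac{t^2}{8\beta^2\sum_{e\in\gamma}J_e^2}\Big).
\]
A union bound over the $O(L^4)$ pairs gives $K\le C\beta(L\log L)^{1/2}$ with
probability at least $1-L^{-a}$. Theorem~\ref{t:time} now yields the statement.
\qed

\end{document}
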